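\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Rm}{\mathrm{Riem}}

\begin{document}

\title{Stationarity of non-radiating vacuum spacetimes near infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a solution to the Einstein vacuum equations outside a spatial ball has a timelike Killing field near infinity, provided that the usual fall-off conditions
$$g-\eta=O(|x|^{-\alpha}),\quad \partial g=O(|x|^{-1-\alpha}),\quad \dots$$
hold for some $\alpha>0$ with constants independent of $t\in\R$. For eternal isolated systems, this answers a question on non-radiating gravitational fields that goes back to Papapetrou. We assume no analyticity, asymptotic expansion, periodicity or gauge condition. As applications:
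\begin{itemize}
\item[(1)] asymptotically flat vacuum metrics that are time-periodic up to a rotation are stationary near infinity;
\item[(2)] if such a metric is complete, chronological and foliated by null-convex cylinders, then it is flat.
\end{itemize}
\end{abstract}

\section{Introduction}

We study the Einstein vacuum equations outside a cylinder,
\begin{equation}\label{eve}
\mathrm{Ric}(g)=0\quad\text{in }\ \Omega_R=\{(t,x)\in\R^{1+3}: r=|x|>R\}.
\end{equation}
Nothing is assumed about the interior, which may contain matter or black holes. A basic expectation in general relativity is that an isolated system which neither emits nor absorbs radiation has a stationary exterior field. It underlies the conjectured description of final states.

The problem was raised by Papapetrou \cite{P57,P65}, for time-periodic and for non-radiating fields. Gibbons and Stewart \cite{GS}, and later Bi\v{c}\'ak, Scholtz and Tod \cite{BST}, treated periodic solutions that are analytic at null infinity. The strongest result we know is due to Alexakis and Schlue \cite{AS}, who removed analyticity. They proved stationarity near infinity for periodic, and for non-radiating, spacetimes that are smooth at null infinity and suitably regular at spacelike infinity. Here smoothness means a complete expansion in powers of $1/r$. The coefficients are shown, one after another, to be independent of time, and unique continuation from infinity \cite{ASS} is then applied.

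Is the expansion needed? It is not part of asymptotic flatness, and the solutions of \cite{CK} are only known to possess its first few terms. We show that bounds alone suffice.

Let $S^{a}$ be the space of smooth functions on $\Omega_R$ such that
$$|\partial_{t,x}^\gamma f(t,x)|\le C_\gamma\, r^{a-|\gamma|}\qquad\text{for all }\gamma\text{ and all }(t,x)\in\Omega_R,$$
and let $S^{-\infty}=\bigcap_a S^a$. For tensors we use Cartesian components. With $\eta$ the Minkowski metric, our only assumption is
\begin{equation}\label{af}
g-\eta\in S^{-\alpha}\quad\text{for some }0<\alpha<1 .
\end{equation}
On a bounded time interval, this is the standard fall-off of a smooth asymptotically flat spacetime. Requiring it uniformly in $t$ expresses the absence of radiation, since a wave entering or leaving at any time would have curvature of size $1/r$ along some null ray.

\begin{theorem}[Stationarity near infinity]\label{main}
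Let $g$ be a smooth Lorentzian metric satisfying \eqref{eve} and \eqref{af}. Then there are $R'\ge R$ and a timelike Killing field $T$ on $\Omega_{R'}$ with $T-\partial_t\in S^{-\alpha}$.
\end{theorem}

\begin{remark}
Condition \eqref{af} also says that the system remains confined, and the proof uses this. The function $t\,\partial_1\partial_2 (1/r)$ solves the flat wave equation and carries no radiation, but it is not stationary.
\end{remark}

\begin{remark}
We state the limits of the result. Condition \eqref{af} involves derivatives of all orders, and we do not derive it from the vanishing of the Bondi news. The non-radiating theorem of \cite{AS} is local near spacelike infinity, so it is not contained in Theorem \ref{main}. Finally, $T$ is obtained only near infinity. We do not know how to continue it through a region with trapped null geodesics.
\end{remark}

Next we apply the theorem to periodic solutions. Call $g$ \emph{periodic up to a rotation} if it is invariant under
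$$\mathfrak f(t,x)=(t+t_0,Ox),\qquad\text{for some } t_0>0,\ O\in SO(3).$$
This includes the helically symmetric metrics that model binaries in circular orbits. Call the cylinder $\{r=c\}$ \emph{null-convex} if $\nabla^2 r(\xi,\xi)>0$ for every nonzero null vector $\xi$ tangent to it. In the Schwarzschild metric this holds for $c>3M$.

\begin{corollary}\label{cor}
Let $g$ solve \eqref{eve} and be periodic up to a rotation. Suppose that the bounds in \eqref{af} hold for $0\le t\le t_0$ and large $r$.
\begin{itemize}
\item[(A)] The conclusion of Theorem \ref{main} holds.
\item[(B)] If $\{r=c\}$ is null-convex for every $c>R$, then $T$ extends to a Killing field on $\Omega_R$.
\item[(C)] Suppose that $g$ is a geodesically complete, chronological vacuum metric on all of $\R^{1+3}$, that the axis $\{r=0\}$ is timelike, and that $\{r=c\}$ is null-convex for every $c>0$. Then $g$ is flat.
\end{itemize}
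\end{corollary}

Our strategy comes from the work of Lei, Ren and Yang \cite{LRY} on the energy-critical wave equation. They use the conformal inversion to turn the absence of radiation into vanishing on a finite light cone, and then apply unique continuation across pseudoconvex surfaces. In their setting, compact support of the data gives vanishing near the vertex of that cone. Here vanishing at the vertex has to be proved. We use the inversions centred at all points of the time axis together, and show that the only obstruction is a static multipole. This multipole is then excluded by following an approximate Killing flow for a very long time. The continuation step uses a Carleman estimate that is uniform in time and needs no information on the light cones of $g$.

Several ingredients are borrowed. Killing transport goes back to Kostant \cite{Ko}. Coupled wave and transport equations for the deformation of a vector field were used in \cite{AIK,IK,AS}. The inversion symmetry of the exterior of a cone is also exploited in \cite{ASh}. The asymptotic analysis in Section \ref{sec3} is in the manner of Agmon and Nirenberg \cite{AN}. Convexified logarithmic weights whose slope avoids the spectrum of the sphere are familiar from elliptic theory \cite{KT}.

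Section \ref{sec2} contains the Carleman estimate and the construction of $T$. Section \ref{sec3} uses the inversion to find the leading term of a non-radiating wave. In Section \ref{sec4} we show that $T$ is Killing to infinite order, and Section \ref{sec5} completes the proofs.

\section{Preliminaries}\label{sec2}

We write $\Box=-\partial_t^2+\Delta$ and enlarge $R$ whenever convenient.

\subsection{A Carleman estimate outside a cylinder}

Put $s=\log r$ and $\omega=x/r$. In this subsection and in Section \ref{sec5}, integrals and the norm $\|\cdot\|$ refer to $L^2(dt\,ds\,d\omega)$. Let
$$Z_0=r\partial_t,\qquad Z_1=r\partial_r,$$
and let $Z_2,Z_3,Z_4$ be the rotation fields. These five fields are skew-adjoint and span a Lie algebra, with $[Z_1,Z_0]=Z_0$. Each $r\partial_\mu$ is a combination of them with coefficients in $S^0$, and conversely. The operator $N=(\frac14-\Delta_\omega)^{1/2}$ has eigenvalues $l+\frac12$, $l=0,1,\dots$. By \eqref{af},
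\begin{equation}\label{Pdef}
\begin{aligned}
r^{5/2}g^{\mu\nu}\partial_\mu\partial_\nu\, r^{-1/2}&=\mathcal P+\sum b^iZ_i+b,\\
\mathcal P&=-Z_0^2+Z_1^2-N^2+\sum Z_ia^{ij}Z_j,
\end{aligned}
\end{equation}
where $a^{ij}=a^{ji}$, $b^i$ and $b$ are real and belong to $S^{-\alpha}$.

For $\tau\ge2$ and $0<\e<1$, our weight is $\varphi=h(s)+\varphi_1$, where
$$h(s)=\tau\Big(s+\frac2\alpha e^{-\alpha s/2}\Big),\qquad \varphi_1=-\frac{3}{5\e}\log\big(1+\e\langle t/r\rangle^{\e}\big).$$
The second term satisfies
\begin{equation}\label{phi1}
0\le Z_1\varphi_1\le\tfrac35,\qquad |Z_0\varphi_1|+|Z^\gamma\varphi_1|\le C_\gamma\e\ \ (|\gamma|\ge2),\qquad e^{2\varphi_1}\le C_\e\langle t/r\rangle^{-6/5}.
\end{equation}
To see this, write $\varphi_1=-\frac35G(\ell)$ with $\ell=\log\langle y\rangle$ and $y=t/r$. Then $0\le G'\le\min(1,\e\langle y\rangle)$ and $G^{(k)}=O(\e)$ for $k\ge2$. Also $-1\le Z_1\ell\le0$, while $Z_0\ell$ and all $Z^\gamma \ell$ with $|\gamma|\geq 2$ are $O(\langle y\rangle^{-1})$.

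The exponent $\frac35$ serves two purposes. It exceeds $\frac12$, so $e^{2\varphi}$ is integrable in $t$. It is less than $1$, so the slope $Z_1\varphi$ can stay between two eigenvalues of $N$.

\begin{lemma}\label{carl}
There are $\e,C,R_0,\tau_0>0$ with the following property. If $\tau\ge\tau_0$, $\tau\in\frac7{10}+\mathbb Z$, and $U\in S^{-\infty}$ is real and vanishes for $r\le R_0$, then
\begin{align}
\tau\|e^\varphi U\|+\|e^\varphi ZU\|&\le C\|e^\varphi\mathcal PU\|,\label{c1}\\
\tau\|e^\varphi U\|&\le 2\|e^\varphi Z_1U\|.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
By cutting off in $t$ and $r$ and using dominated convergence, we may assume that $U$ has compact support. Implicit constants below do not depend on $\e,\tau,R_0$. Set
$$v=e^\varphi U,\qquad p=Z_1\varphi,\qquad E=|Zv|^2+\tau^2v^2 .$$
We have $h'=\tau(1-r^{-\alpha/2})$ and $h''=\frac\alpha2\tau r^{-\alpha/2}$. Taking $R_0^{-\alpha/2}\le\frac12$, we get from \eqref{phi1}
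$$\tfrac\tau2\le p\le2\tau,\quad Z_1p=h''+O(\e),\quad |Z_0p|+|Z_0Z_1p|\lesssim\e,\quad Z^\gamma p=O(\tau).$$
Estimate \eqref{c2} follows from $\langle (Z_1-p)v,v\rangle=-\int pv^2$.

Conjugation by $e^\varphi$ replaces $Z_1$ by $Z_1-p$ and $Z_0$ by $Z_0-Z_0\varphi_1$. The second replacement costs $O(\e E^{1/2})$. Hence
$$e^\varphi\mathcal PU=(\mathcal S+\mathcal A)v+O(\e E^{1/2}),$$
with the symmetric and skew operators
\begin{align*}
\mathcal S&=-Z_0^2+Z_1^2-N^2+p^2+\sum Z_ia^{ij}Z_j+a^{11}p^2,\\
\mathcal A&=-(pZ_1+Z_1\circ p)-\sum(pa^{1j}Z_j+Z_j\circ pa^{1j}).
\end{align*}
Define
$$\mathcal M=\|e^\varphi\mathcal PU\|^2+\int(\e+\tau^{-1}+\tau r^{-\alpha})E .$$
In particular $\tau\int v^2\le\mathcal M$. We shall bound $\int(1+h'')E$ by a multiple of $\mathcal M$.

\smallskip
\textbf{Step 1}: the commutator. Let $\mathcal S_0,\mathcal A_0$ be the operators obtained by setting $a^{ij}=0$. Since $N$ commutes with $\mathcal A_0$, integration by parts gives
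\begin{align*}
2\langle\mathcal S_0v,\mathcal A_0v\rangle=\int\Big(&4p(Z_0v)^2+4(Z_1p)\big((Z_1v)^2+p^2v^2\big)-(Z_1^3p)v^2\\
&-4(Z_0p)Z_0v\,Z_1v-2(Z_0Z_1p)\,v\,Z_0v\Big).
\end{align*}
The operator $[\mathcal S,\mathcal A]-[\mathcal S_0,\mathcal A_0]$ has order at most two in the $Z_i$. Its coefficients and their $Z$-derivatives are $O(\tau r^{-\alpha})$, except for a zeroth order term that is $O(\tau^3r^{-\alpha})$. Its quadratic form is therefore $O(\int\tau r^{-\alpha}E)$. Expanding $\|(\mathcal S+\mathcal A)v\|^2$, we obtain
\begin{equation}\label{s1}
\|\mathcal Sv\|^2+\|\mathcal Av\|^2+\int\big(\tau(Z_0v)^2+h''\tau^2v^2\big)\lesssim\mathcal M .
\end{equation}
Moreover $2pZ_1v=-\mathcal Av+O(\tau|v|+\tau r^{-\alpha}|Zv|)$, so
\begin{equation}\label{s2}
\tau\int(Z_1v)^2\lesssim\mathcal M .
\end{equation}

\textbf{Step 2}: the region where $h''$ is small. Let $\zeta$ be a fixed smooth function of $h''$, equal to $1$ for $h''\le\alpha/80$ and to $0$ for $h''\ge\alpha/40$. Then $Z_1\zeta=O(1)$. On the support of $\zeta$,
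$$\tau-\tfrac1{20}\le p\le\tau+\tfrac35 .$$
By the choice of $\tau$, this interval is at distance at least $\frac1{10}$ from the spectrum of $N$. The operator $J=\mathrm{sgn}(\tau-N)$ is an isometry of $L^2(\mathbb S^2)$ that commutes with every $Z_i$. At each $(t,s)$ in the support of $\zeta$ it satisfies $J(p^2-N^2)\ge\tau/20$. Pairing $\mathcal Sv$ with $\tau\zeta^2Jv$ and integrating by parts, we find
$$\tau^2\|\zeta v\|^2\lesssim\tau\|\mathcal Sv\|\,\|\zeta v\|+\tau\int\big((Z_0v)^2+(Z_1v)^2+v^2+r^{-\alpha}E\big).$$
With \eqref{s1} and \eqref{s2}, this gives $\tau^2\|\zeta v\|^2\lesssim\mathcal M$. Where $\zeta\neq1$ we have $h''\gtrsim1$. Hence
\begin{equation}\label{s3}
\int(1+h'')\tau^2v^2\lesssim\mathcal M .
\end{equation}

\textbf{Step 3}: angular derivatives. The function $\kappa=1+h''$ satisfies $\kappa+|Z_1\kappa|\lesssim\tau$. Pairing $\mathcal Sv$ with $\kappa v$ gives
$$\int\kappa|Nv|^2\lesssim\|\mathcal Sv\|^2+\int\kappa\tau^2v^2+\tau\int\big((Z_0v)^2+(Z_1v)^2+v^2+r^{-\alpha}E\big)\lesssim\mathcal M .$$
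Together with \eqref{s1}--\eqref{s3}, this shows that $\int\kappa E\lesssim\mathcal M$. Finally $\tau r^{-\alpha}\le\frac2\alpha R_0^{-\alpha/2}\kappa$. For small $\e$ and large $\tau_0,R_0$, the integral in $\mathcal M$ can thus be absorbed. Since $e^\varphi|ZU|\lesssim E^{1/2}$, we obtain \eqref{c1}.
\end{proof}

\subsection{Killing transport from infinity}

Choose an orthonormal coframe $\theta^a$ with $\theta^a-dx^a\in S^{-\alpha}$. Let $A\in S^{-1-\alpha}$ be its connection form, $F$ the curvature form, and $W\in S^{-2-\alpha}$ the array of frame components of the Riemann tensor. Thus
\begin{equation}\label{struct}
d\theta+A\wedge\theta=0,\qquad dA+A\wedge A=F,\qquad F^a{}_b=\tfrac12W^a{}_{bcd}\,\theta^c\wedge\theta^d .
\end{equation}
In vacuum, the Bianchi identities give $\nabla^\mu\nabla_\mu\Rm=\Rm*\Rm$. In the frame this reads
\begin{equation}\label{wave}
g^{\mu\nu}\partial_\mu\partial_\nu W=(\partial\theta+A)*\partial W+(\partial A+\partial\theta*A+A*A+W)*W,
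\end{equation}
where $*$ denotes sums of products whose coefficients are smooth functions of the components of $\theta$.

Let $T$ be a vector field, identified with its frame components. Let $\lambda$ be a function with values in $\mathfrak{so}(1,3)$, and put $\Lambda=\lambda-A(T)$. Pull back by the flow of $T$, and rotate the frame with generator $-\Lambda$. The resulting first variation of $(\theta,A,W)$ is
\begin{equation}\label{var}
\begin{aligned}
B&=\Lie_T\theta-\Lambda\theta=dT+AT-\lambda\theta,\\
P&=\Lie_TA+d\Lambda+[A,\Lambda]=d\lambda+[A,\lambda]+F(T,\cdot),\\
\psi&=T(W)-\Lambda\cdot W .
\end{aligned}
\end{equation}
These operations take solutions to solutions, so $(B,P,\psi)$ solves the linearizations of \eqref{struct} and \eqref{wave}. Note that
\begin{equation}\label{lieg}
\Lie_Tg=\eta_{ab}(B^a\otimes\theta^b+\theta^a\otimes B^b).
\end{equation}
Hence $T$ is Killing if $B=0$. Conversely, if $T$ is Killing and $\lambda=\nabla T$, then $B=0$ and $P=0$.

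With $L=r\partial_r$, we determine $(T,\lambda)$ by
\begin{equation}\label{transport}
B(L)=0,\qquad P(L)=0 .
\end{equation}
This is a linear system of ordinary differential equations along the radial rays, and it does not depend on the choice of frame.

\begin{lemma}\label{system}
System \eqref{transport} has a unique solution with $T-\partial_t\in S^{-\alpha}$ and $\lambda\in S^{-1-\alpha}$. For this solution, $\psi$ and $Y=(r^{-2}B,\,r^{-1}P)$ belong to $S^{-3-\alpha}$ and satisfy
\begin{align}
r^2g^{\mu\nu}\partial_\mu\partial_\nu\psi&=M_1\,(\psi,Z\psi,Y,ZY),\label{eqpsi}\\
Z_1Y&=M_2\,(\psi,Y),\label{eqY}
\end{align}
with matrices $M_1\in S^{-\alpha}$ and $M_2\in S^0$. If $\psi\in S^{-b}$ for some $b\ge3+\alpha$, then $Y\in S^{-b}$.
\end{lemma}

\begin{proof}
The operator $\mathcal If(t,x)=\int_1^\infty f(t,\mu x)\,d\mu/\mu$ preserves $S^{-a}$ for $a>0$, and $L\mathcal If=-f$. With $e_0=(1,0,0,0)$, the problem is equivalent to
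$$\lambda=\mathcal I\big([A(L),\lambda]+F(T,L)\big),\qquad T=e_0+\mathcal I\big(A(L)T-\lambda\theta(L)\big).$$
Here $A(L)\in S^{-\alpha}$, $\theta(L)\in S^1$ and $F(\cdot,L)\in S^{-1-\alpha}$. Substitute the first equation into the term $\lambda\theta(L)$ of the second. For each $k$, this gives a contraction for $(T-e_0,r\lambda)$ in the $S^{-\alpha}$ norm of order $k$, on $\Omega_{R_k}$ with $R_k$ large. For $R<r\le R_k$, the differential equations give the same bounds, uniformly in $t$. This proves existence and uniqueness, and \eqref{var} gives $\psi,Y\in S^{-3-\alpha}$.

Linearize \eqref{wave}. Every term containing $B$ or $P$ also contains $W$ or one of its derivatives. The coefficients of
$$\partial\psi,\quad \psi,\quad \partial B,\quad B,\quad \partial P,\quad P$$
lie respectively in $S^{-1-\alpha}$, $S^{-2-\alpha}$, $S^{-3-\alpha}$, $S^{-4-\alpha}$, $S^{-2-\alpha}$, $S^{-3-\alpha}$. This is \eqref{eqpsi}.

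Next linearize \eqref{struct} and contract with $L$. By \eqref{transport} and Cartan's formula,
\begin{equation}\label{BP}
\begin{aligned}
\Lie_LB&=-A(L)B+P\,\theta(L),\\
\Lie_LP^a{}_b&=-[A(L),P]^a{}_b+\psi^a{}_{bcd}\,\theta^c(L)\theta^d-W^a{}_{bcd}\,\theta^d(L)B^c .
\end{aligned}
\end{equation}
For a one-form $\beta$ we have $(\Lie_L\beta)_t=L\beta_t$ and $(\Lie_L\beta)_i=r^{-1}L(r\beta_i)$. So \eqref{BP} gives \eqref{eqY}.

Since $rB$ and $rP$ tend to zero, we may integrate \eqref{BP} from infinity using $\mathcal I$. Suppose that $\psi\in S^{-b}$ and $Y\in S^{-b'}$, with $3+\alpha\le b'\le b$, and let $b''=\min(b,b'+\alpha)$. The second equation gives $P\in S^{1-b''}$, and then the first gives $B\in S^{2-b''}$. After finitely many repetitions, $Y\in S^{-b}$.
\end{proof}

From now on $T$ denotes this vector field.

\section{Conformal inversion}\label{sec3}

In the region $|t|<r$, consider the inversion
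$$(t',x')=\frac{(t,x)}{r^2-t^2},\qquad w'(t',x')=(r^2-t^2)\,w(t,x).$$
It sends the adjacent halves of null infinity to the cone $|t'|=|x'|$, and spacelike infinity to the vertex. Introduce polar coordinates about the vertex,
$$t'=e^{-z}\sinh\vartheta,\qquad x'=e^{-z}\cosh\vartheta\ \omega .$$
Thus $t=e^z\sinh\vartheta$ and $r=e^z\cosh\vartheta$. For $v=|x'|w'=rw$, the identity $\partial_r^2-\partial_t^2=e^{-2z}(\partial_z^2-\partial_\vartheta^2)$ gives
\begin{equation}\label{ode}
\partial_z^2v=\mathcal Kv+f,\qquad \mathcal K=\partial_\vartheta^2-\frac{\Delta_\omega}{\cosh^2\vartheta},\qquad f=e^{2z}\,r\,\Box w .
\end{equation}
We regard \eqref{ode} as an equation in $\mathcal H=L^2(\R\times\mathbb S^2,d\vartheta\,d\omega)$. That $v(z)$ belongs to $\mathcal H$ is the form in which we use the vanishing of the radiation field.

On spherical harmonics of degree $l$, $\mathcal K$ is the P\"oschl--Teller operator $\partial_\vartheta^2+l(l+1)\cosh^{-2}\vartheta$. With domain $H^2(\R)$, its spectrum is $(-\infty,0]\cup\{1^2,\dots,l^2\}$. The direct sum $\mathcal K$ is therefore self-adjoint, and
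\begin{equation}\label{spec}
\mathrm{spec}\,\mathcal K=(-\infty,0]\cup\{k^2:k=1,2,\dots\}.
\end{equation}

By a \emph{multipole of order $q$} we mean a function of $x$ alone that is harmonic on $\R^3\setminus\{0\}$ and homogeneous of degree $-q$.

\begin{lemma}\label{asym}
Let $b>1$, $w\in S^{-b}$ and $\Box w\in S^{-b-2-\alpha}$. Then $w-H\in S^{-b-\alpha/2}$, where $H$ is zero or a multipole of integer order $q\in[b,b+\alpha)$.
\end{lemma}

\begin{proof}
After multiplying by a cutoff in $r$, we may assume that $w$ is smooth on $\R^{1+3}$ and vanishes for $r\le R$. Fix a non-integer $c\in(b+\frac\alpha2,b+\alpha)$, and put $\beta=b-1>0$ and $\nu=c-1$.

\smallskip
\textbf{Step 1}: expansion at the vertex. In $|t|<r$, the fields $\partial_z$ and $\partial_\vartheta$ are combinations of the $r\partial_\mu$ with bounded coefficients. Hence $v$ and its derivatives are $O(e^{-\beta z}\cosh^{-\beta}\vartheta)$. It follows that $v\in C^2([0,\infty);\mathcal H)$, that $v(z)$ is in the domain of $\mathcal K$, and that
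$$\|v(z)\|_{\mathcal H}\lesssim e^{-\beta z},\qquad\|f(z)\|_{\mathcal H}\lesssim e^{-\nu z}.$$
Split $v=v_++v_-$ and $f=f_++f_-$ according to the spectral subspaces $\mathcal K>\nu^2$ and $\mathcal K<\nu^2$. Let $k_0=\lfloor\nu\rfloor$.

On the first subspace, $\Gamma=\sqrt{\mathcal K}\ge k_0+1>\nu$ by \eqref{spec}. The bounded solution is
$$v_+(z)=e^{-z\Gamma}v_+(0)-\int_0^\infty\frac{e^{-|z-z'|\Gamma}-e^{-(z+z')\Gamma}}{2\Gamma}f_+(z')\,dz'=O(e^{-\nu z}).$$
On the second subspace, $\|\mathcal K^{-1/2}\sinh(y\sqrt{\mathcal K})\|\le ye^{k_0y}$ for $y\ge0$. Therefore
$$u(z)=\int_z^\infty\mathcal K^{-1/2}\sinh\big((z'-z)\sqrt{\mathcal K}\big)f_-(z')\,dz'=O(e^{-\nu z}).$$
After projection onto any bounded spectral interval, $v_--u$ solves the homogeneous equation and is $O(e^{-\beta z})$. On an interval in $(-\infty,0]$ such a solution vanishes, by conservation of energy. On the eigenspace of $k^2$ it equals $e^{-kz}\phi_k$, with $\phi_k=0$ unless $k\ge\beta$. There is at most one integer $k$ in $[\beta,\nu)$, so
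\begin{equation}\label{exp}
\|v(z)-e^{-kz}\phi_k\|_{\mathcal H}\lesssim e^{-\nu z},\qquad z\ge0 .
\end{equation}
If there is no such integer, the term $e^{-kz}\phi_k$ is absent. In that case we put $H=0$ and go directly to Step 3.

\smallskip
\textbf{Step 2}: moving the centre of inversion. The hypotheses are invariant under time translation. Thus \eqref{exp} applies to $w(t_1+\cdot,\cdot)$, with a constant independent of $t_1\in\R$. Let $q=k+1<c$ and $D=\{|t|<\frac12,\ 1<r<2\}$. We obtain functions $H_{t_1}$, homogeneous of degree $-q$ in $(t,x)$, such that
\begin{equation}\label{cell}
\big\|w(t_1+\rho t,\rho x)-\rho^{-q}H_{t_1}(t,x)\big\|_{L^2(D)}\le C\rho^{-c}\qquad(\rho\ge2,\ t_1\in\R).
\end{equation}
Comparing two centres $t_1,t_2$ gives
\begin{equation}\label{compare}
H_{t_2}(t,x)=H_{t_1}\Big(t+\frac{t_2-t_1}{\rho},x\Big)+O(\rho^{q-c})
\end{equation}
in $L^2$ of the set where both arguments lie in $D$.

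First fix $t_1,t_2$ and let $\rho\to\infty$. This shows that $H=H_{t_1}|_D$ does not depend on $t_1$. Then take $t_1=0$ and $t_2=a\rho$ in \eqref{compare}, and let $\rho\to\infty$ again. We get $H(t+a,x)=H(t,x)$, so $H$ does not depend on $t$. Finally, $\rho^qw(\rho\,\cdot)\to H$ in $L^2(D)$, while $\Box(\rho^qw(\rho\,\cdot))=O(\rho^{q-c})$. Hence $H$ is harmonic, and it extends to a multipole of order $q$.

\smallskip
\textbf{Step 3}: pointwise bounds. The function $(w-H)(t_1+\rho t,\rho x)$ is $O(\rho^{-c})$ in $L^2(D)$ and $O(\rho^{-b})$ in every $C^n(D)$, uniformly in $t_1$. Interpolating with $n$ large gives $w-H\in S^{-c'}$ for every $c'<c$.
\end{proof}

\begin{corollary}\label{dich}
Let $w\in S^{-b_0}$ be vector valued, with $b_0>1$. Suppose that, for every $b\ge b_0$, $w\in S^{-b}$ implies $\Box w\in S^{-b-2-\alpha}$. Then either $w\in S^{-\infty}$, or there is a nonzero multipole $H$ of integer order $q\ge b_0$ with $w-H\in S^{-q-\alpha/4}$.
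\end{corollary}

\begin{proof}
Suppose that $q=\sup\{b:w\in S^{-b}\}$ is finite. Choose $b\ge b_0$ with $b>q-\frac\alpha4$ and $w\in S^{-b}$, and apply Lemma \ref{asym}. Since $w\notin S^{-b-\alpha/2}$, the multipole $H$ is nonzero and has order less than $b+\frac\alpha2$. Its order must then be $q$, and $b+\frac\alpha2>q+\frac\alpha4$.
\end{proof}

\section{Vanishing of the deformation at infinity}\label{sec4}

Corollary \ref{dich} leaves open the possibility that $\psi$ is asymptotic to a multipole. Since $\psi$ is the derivative of the curvature along $T$, the curvature would then grow linearly along the flow. To reach a contradiction, we must also control the drift of the flow relative to the given coordinates.

\begin{lemma}\label{inf}
We have $\psi\in S^{-\infty}$ and $Y\in S^{-\infty}$.
\end{lemma}

\begin{proof}
By Lemma \ref{system}, it suffices to treat $\psi$. Suppose that $\psi\notin S^{-\infty}$. By \eqref{var}, $W\notin S^{-\infty}$ as well.

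\smallskip
\textbf{Step 1}: leading terms. Corollary \ref{dich} applies to $W$ by \eqref{wave}, and to $\psi$ by Lemma \ref{system}. There are nonzero multipoles $Q$ and $\Psi$, of integer orders $q\ge3$ and $m$, such that
$$W-Q\in S^{-q-\alpha/4},\qquad\psi-\Psi\in S^{-m-\alpha/4}.$$
Since $\partial_tQ=0$, $T-\partial_t\in S^{-\alpha}$ and $\Lambda\in S^{-1-\alpha}$, formula \eqref{var} gives $\psi\in S^{-q-1-\alpha/4}$. Therefore
\begin{equation}\label{gap}
m\ge q+2 .
\end{equation}
Lemma \ref{system} gives $B\in S^{2-m}$. By \eqref{lieg}, $\Lie_Tg\in S^{2-m}$. Thus the tensor $\Lie_T\nabla$, the Lie derivative of the connection, is $O(r^{1-m})$. Moreover $\Lie_T\Rm$ is the sum of $\psi_{abcd}\,\theta^a\otimes\theta^b\otimes\theta^c\otimes\theta^d$ and terms of the form $W*B$. In Cartesian components, uniformly in $t$,
\begin{equation}\label{lead}
\Rm=Q+O(r^{-q-\alpha/4}),\qquad\Lie_T\Rm=\Psi+O(r^{-m-\alpha/4}).
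\end{equation}

\textbf{Step 2}: the flow is nearly a translation. Let $\Phi_\sigma$ be the flow of $T$. For large $\rho$, let $\Sigma_\rho=\{t=0,\ r\ge\rho\}$. Denote by $d_\sigma(x)$ the spatial part of $\Phi_\sigma(0,x)-(0,x)$, and put $c_\sigma=d_\sigma((\rho,0,0))$. Consider a time $\sigma\le\rho^{m-q}$ such that, throughout $[0,\sigma]$,
\begin{equation}\label{boot}
|d|\le\tfrac12r,\qquad|D\Phi-I|\le\tfrac12\qquad\text{on }\Sigma_\rho .
\end{equation}
We have
$$\Phi_\sigma^*\nabla-\nabla=\int_0^\sigma\Phi_{\sigma'}^*(\Lie_T\nabla)\,d\sigma',$$
and the Christoffel symbols of $g$ are $O(r^{-1-\alpha})$. Their transformation law therefore gives
$$|D^2\Phi_\sigma|\lesssim r^{-1-\alpha}+\sigma r^{1-m}\qquad\text{on }\Sigma_\rho .$$
For fixed $\sigma$, $D\Phi_\sigma\to I$ as $r\to\infty$, because $DT=O(r^{-1-\alpha})$. Integrating along rays, we find
$$|D\Phi_\sigma-I|\lesssim r^{-\alpha}+\sigma r^{2-m}\lesssim\rho^{-\alpha}+\rho^{2-q}.$$
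Each point of $\Sigma_\rho$ can be joined to $(0,(\rho,0,0))$ by a path in $\Sigma_\rho$ of length $O(r)$. Since $q\ge3$, we conclude that
\begin{equation}\label{trans}
|D\Phi_\sigma-I|\lesssim\rho^{-\alpha},\qquad|d_\sigma(x)-c_\sigma|\lesssim\rho^{-\alpha}r\qquad\text{on }\Sigma_\rho .
\end{equation}
For large $\rho$, this strictly improves \eqref{boot} as long as $|c_\sigma|\le\rho/4$. The suprema of $|d_\sigma|/r$ and $|D\Phi_\sigma-I|$ over $\Sigma_\rho$ are continuous in $\sigma$, by the uniform bounds on $T$. So the flow exists and satisfies \eqref{trans} on an interval $[0,\sigma_\rho]$, where $|c_\sigma|\le\rho/4$ throughout, and
\begin{equation}\label{stop}
\text{either}\quad|c_{\sigma_\rho}|=\rho/4,\qquad\text{or}\quad\sigma_\rho=\rho^{m-q}.
\end{equation}

\textbf{Step 3}: passage to the limit. Fix $y\in\R^3$ with $|y|\ge1$. Evaluate
$$\Phi_{\sigma_\rho}^*\Rm-\Rm=\int_0^{\sigma_\rho}\Phi_\sigma^*(\Lie_T\Rm)\,d\sigma$$
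at $(0,\rho y)$ and multiply by $\rho^q$. By \eqref{lead}, \eqref{trans} and $\sigma_\rho\le\rho^{m-q}$,
$$Q(y+c_{\sigma_\rho}/\rho)-Q(y)=\rho^{q-m}\int_0^{\sigma_\rho}\Psi(y+c_\sigma/\rho)\,d\sigma+o(1)$$
as $\rho\to\infty$. The images of $\rho^{q-m}d\sigma$ under $\sigma\mapsto c_\sigma/\rho$ are positive measures of mass at most $1$ on the closed ball of radius $\frac14$. Along a sequence $\rho\to\infty$, they converge weakly to a measure $\mu$, and $c_{\sigma_\rho}/\rho\to y_0$. Thus
\begin{equation}\label{limit}
Q(y+y_0)-Q(y)=\int\Psi(y+y')\,d\mu(y'),\qquad|y|\ge1 .
\end{equation}
By \eqref{stop}, either $|y_0|=\frac14$ or $\mu$ has mass $1$.

Now let $|y|\to\infty$. By \eqref{gap}, the right side of \eqref{limit} is $O(|y|^{-q-2})$. The left side is $y_0\cdot\nabla Q(y)+O(|y|^{-q-2})$. By homogeneity, $y_0\cdot\nabla Q=0$. A nonzero function tending to zero at infinity cannot be constant along all lines in one direction, so $y_0=0$. Hence $\mu$ has mass $1$, and \eqref{limit} becomes $0=\Psi(y)+O(|y|^{-m-1})$. This forces $\Psi=0$, a contradiction.
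\end{proof}

\section{Proof of the main results}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\e$ and $R_0$ from Lemma \ref{carl}, and let $R_1\ge R_0$ be a number to be fixed. Let $\chi(r)$ be a smooth function with $\chi=0$ for $r\le R_1$ and $\chi=1$ for $r\ge2R_1$. By Lemma \ref{inf}, the functions
$$U=\chi r^{1/2}\psi,\qquad V=\chi r^{1/2}Y$$
belong to $S^{-\infty}$. Write $|U|_1=|U|+|ZU|$, and let $\mathbf 1$ be the indicator function of $\{R_1\le r\le2R_1\}$. From \eqref{Pdef}, \eqref{eqpsi}, \eqref{eqY} and the $Z$-derivatives of \eqref{eqY}, we get
\begin{align*}
|\mathcal PU|&\le Cr^{-\alpha}(|U|_1+|V|_1)+C'\mathbf 1,\\
|Z_1V|+|Z_1ZV|&\le C(|U|_1+|V|_1)+C'\mathbf 1,
\end{align*}
where $C$ does not depend on $R_1$.

By \eqref{phi1}, the quantities $X_U=\|e^\varphi|U|_1\|$ and $X_V=\|e^\varphi|V|_1\|$ are finite. For the same reason, $\|e^\varphi\mathbf 1\|\le C'e^{h_1}$ with $h_1=h(\log2R_1)$. Here and below, $C$ and $C'$ do not depend on $\tau$. Apply \eqref{c1} to $U$, and \eqref{c2} to $V$ and $ZV$:
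$$X_U\le CR_1^{-\alpha}(X_U+X_V)+C'e^{h_1},\qquad\tau X_V\le C(X_U+X_V)+C'e^{h_1}.$$
Fix $R_1$ with $CR_1^{-\alpha}\le\frac14$. For all large admissible $\tau$, we obtain
$$X_U+X_V\le C'e^{h_1}.$$
In $r\ge3R_1$ we have $h-h_1\ge\frac\tau2\log\frac32$, and $\varphi_1$ does not depend on $\tau$. Letting $\tau\to\infty$ gives $\psi=0$ and $Y=0$ there. In particular $B=0$, so $T$ is Killing by \eqref{lieg}. Since $T-\partial_t\in S^{-\alpha}$, it is timelike for large $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
\textbf{Statement (A)}: The powers of $\mathfrak f$ are Euclidean isometries that preserve $r$. So the bounds on one period give \eqref{af} for all $t$ and large $r$, and Theorem \ref{main} applies.

\smallskip
\textbf{Statement (B)}: We use the extension theorem of Ionescu and Klainerman \cite{IK}, in the following form. Let $\mathcal O=\{f<0\}$ be a domain in a smooth Ricci-flat Lorentzian manifold, and let $p\in\partial\mathcal O$ with $df(p)\ne0$. Suppose that $\nabla^2f(\xi,\xi)<0$ for every nonzero null vector $\xi$ at $p$ with $\xi(f)=0$. Then every Killing field on $\mathcal O$ extends as a Killing field to a neighbourhood of $p$.

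Extend $(T,\lambda)$ to all of $\Omega_R$ by solving \eqref{transport}. By the uniqueness in Lemma \ref{system}, this pair is invariant under $\mathfrak f$. Let $c$ be the infimum of those $c'>R$ for which $B=0$ on $\Omega_{c'}$, and suppose that $c>R$.

Taking $f=c-r$, we obtain a Killing extension $\tilde T$ of $T|_{\Omega_c}$ near each point of $\{r=c\}$. The pair $(\tilde T,\nabla\tilde T)$ solves \eqref{transport}, so it coincides with $(T,\lambda)$ near that point. Thus $B=0$ in a neighbourhood of the cylinder. The cylinder is compact modulo $\mathfrak f$, so $B=0$ on $\Omega_{c'}$ for some $c'<c$. This contradicts the definition of $c$.

\smallskip
\textbf{Statement (C)}: By (B), $T$ is Killing away from the axis. Transport $(T,\nabla T)$ from the hyperplane $\{x_1=-1\}$ along the lines parallel to $\partial_1$, using $B(\partial_1)=0$ and $P(\partial_1)=0$. The result is smooth, and it agrees with $(T,\nabla T)$ on the dense set of lines that miss the axis. Hence $T$ extends to a Killing field on $\R^{1+3}$.

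Next, $r$ is unbounded along every inextendible null geodesic. Indeed, such a geodesic is not contained in the timelike axis, and by null-convexity $r$ has no positive local maximum along it. So $r$ eventually increases in one of the two directions. If it had a finite limit $c>0$, compactness modulo $\mathfrak f$ would yield a null geodesic segment inside $\{r=c\}$. This is excluded by null-convexity.

If $T$ were not timelike at some point, there would be a null geodesic through that point orthogonal to $T$. Orthogonality to a Killing field is preserved along geodesics, and this geodesic reaches the region where $T$ is timelike. That is impossible, so $T$ is timelike everywhere. It is complete because $g$ is geodesically complete. By Anderson's theorem \cite{An}, a geodesically complete, chronological, stationary vacuum spacetime is flat.
\end{proof}

\end{document}
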